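\documentclass{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\be}{\mathbf{e}}
\DeclareMathOperator{\dist}{dist}

\title{Furstenberg sets in higher dimensions under the polynomial Wolff axiom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an $s$-Furstenberg set in $\R^n$ whose lines satisfy the $t$-Frostman polynomial Wolff axiom has dimension at least $s+\frac{n-1}{2}(\sqrt{s^2+4st}-s)$. For $s=t=1$ this is $1+0.618\ldots(n-1)$. As a consequence of the method, the same bound holds for Kakeya sets of generic families of curves. We also show that the higher-dimensional Furstenberg conjecture of Wang and Wu fails, for some $t>1$, in every dimension $n\ge7$.
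\end{abstract}

\maketitle

\section{Introduction}

A planar set is an $(s,t)$-Furstenberg set if it meets each member of a $t$-dimensional family of lines in dimension at least $s$. Ren and Wang \cite{RW}, building on Orponen and Shmerkin \cite{OS1,OS2}, showed that its Hausdorff dimension is at least $\min\{s+t,\frac{3s+t}{2},s+1\}$, which is sharp. In $\R^n$ the lines can cluster near planes and other varieties of low degree. This paper concerns the version of the problem that forbids such clustering. It contains the Kakeya problem.

Throughout, $d=n-1\ge1$, and points of $\R^n$ are written $(y,z)\in\R^d\times\R$. For $a,b\in[-1,1]^d$, the \emph{straight $\delta$-tube} with parameter $(a,b)$ is
\[
\{(y,z): z\in[0,1],\ |y-b-za|\le\delta\}.
\]
A set of tubes is $\delta$-separated if its parameters are. We write $|Y|_\delta$ for the number of dyadic $\delta$-cubes meeting $Y$. A nonempty bounded set $Y$ is a \emph{$(\delta,s,A)$-set} if $|Y\cap B|_\delta\le Ar^s|Y|_\delta$ for every ball $B$ of radius $r\ge\delta$.

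\begin{definition}
A set $\cT$ of $\delta$-tubes satisfies the \emph{$t$-Frostman polynomial Wolff axiom} with error $A$ and complexity $E$ if
\[
|\{T\in\cT:T\subset U\}|\le A|U|^t|\cT|
\]
for every semialgebraic set $U\subset\R^n$ of complexity at most $E$.
\end{definition}

Wang and Wu \cite{WW} proposed the following extension of the planar theorem.

\begin{conjecture}\label{conj}
Let $n\ge4$, $s\in(0,1]$, $t\in(0,2)$ and $\eps>0$. There are $\eta>0$ and $E$ such that the following holds for small $\delta$. If $\cT$ is a $\delta$-separated set of straight $\delta$-tubes satisfying the $t$-Frostman polynomial Wolff axiom with error $\delta^{-\eta}$ and complexity $E$, and $Y(T)\subset T$ are $(\delta,s,\delta^{-\eta})$-sets, then
\[
\Big|\bigcup_{T\in\cT}Y(T)\Big|_\delta\ge\delta^{-s-d\min\{t,\frac{s+t}2,1\}+\eps}.
\]
\end{conjecture}

The case $s=t=1$ goes back to Guth and Zahl \cite{GZ}. It implies the Kakeya conjecture, because a maximal family of tubes with separated directions satisfies the axiom, by Katz and Rogers \cite{KR}. In $\R^3$ this case is the theorem of Wang and Zahl \cite{WZ}. For large $n$, Wolff's hairbrush argument \cite{W1} gives the exponent $\frac{n+2}2$. Hickman, Rogers and Zhang \cite{HRZ} and Zahl \cite{Z} reach $(2-\sqrt2)n+O(1)\approx0.586n$, using a multiscale strengthening of the axiom that they verify for separated directions. The recent sharp Furstenberg estimates of \cite{OS3,CSWZ} assume a different, local kind of non-concentration.

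More is known for straight tubes with separated directions. Katz and Tao \cite{KT} obtained about $0.596n$ for Minkowski dimension, and far stronger results have recently been announced; see \cite{O1,O2} and the discussion in \cite{Ku}. Separation of directions is a substantially stronger hypothesis than an axiom of Wolff type. For example, it excludes the complex Heisenberg example of \cite{KLT}.

Our main result assumes nothing about directions.

\begin{theorem}\label{thm:main}
Let $n\ge2$, $s\in(0,1]$, $t\in(0,2]$ and $\eps>0$. There are $\eta>0$ and $E$ such that, for small $\delta$, every nonempty $\cT$ and every $Y$ as in Conjecture~\ref{conj} satisfy
\[
\Big|\bigcup_{T\in\cT}Y(T)\Big|_\delta\ge\delta^{-s-\frac{n-1}{2}\left(\sqrt{s^2+4st}-s\right)+\eps}.
\]
\end{theorem}

Let $\theta=\theta(s,t)\in(0,1)$ be the root of
\begin{equation}\label{eq:theta}
t\theta^2=s(1-\theta).
\end{equation}
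The exponent in Theorem~\ref{thm:main} is $s+\theta td$. For $s=t=1$ it equals
\[
1+\frac{\sqrt5-1}{2}(n-1).
\]
To our knowledge, no slope above $2-\sqrt2$ was known under the polynomial Wolff axiom. Whenever $t<2s$ we have $\theta>\frac12$, so the gain over the elementary exponent $s+\frac12td$ grows linearly with $n$. For $t\le s$ the conjecture predicts $\theta=1$, and we obtain $\theta\ge1-t/s$ in all dimensions. We do not expect the exponent to be sharp, and it gives nothing new for $t\ge2s$.

\subsection{Curved Kakeya and Furstenberg sets}
The proof uses neither straightness nor any symmetry of the family of lines. Let $Q\subset\R^{2d}$ be open, let $J$ be an open interval, and let $(x,z)\mapsto\pi_z(x)\in\R^d$ be smooth on $Q\times J$. It defines curves $\ell_x=\{(\pi_z(x),z):z\in J\}$. We write $D\pi_z$ for the derivative in $x$, and assume:
\begin{itemize}
\item[(N1)] for each $z$, the map $x\mapsto(\pi_z(x),\partial_z\pi_z(x))$ is a local diffeomorphism;
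\item[(N2)] for each $x$ and each $d$-dimensional subspace $V\subset\R^{2d}$, the function $z\mapsto\det(D\pi_z(x)|_V)$ has no zero of infinite order.
\end{itemize}

\begin{theorem}\label{thm:curved}
Assume (N1) and (N2), and let $s\in(0,1]$. Let $\Gamma\subset Q$ be a nonempty Borel set, and let $F\subset\R^n$ satisfy $\dim_H(F\cap\ell_x)\ge s$ for all $x\in\Gamma$. Then
\[
\dim_HF\ge s+\frac{\sqrt{s^2+4s}-s}{2}\,\min\{\dim_H\Gamma,n-1\}.
\]
\end{theorem}

The main examples are the curves $\ell_{a,b}=\{p:\nabla_a\phi(p,a)=b\}$ of a H\"ormander phase $\phi$. For these, (N1) is the usual curvature condition, and $\ker D\pi_z$ is the graph of the symmetric matrix $A(z)=\nabla_a^2\phi$, evaluated along the curve. Every $d$-dimensional subspace of $\R^{2d}$ has a Lagrangian complement. So the determinant in (N2) is, up to a nonvanishing factor, a nonzero polynomial of degree at most $d$ in the entries of $A(z)$. Thus (N2) holds wherever the monomials of degree at most $d$ in the entries $A_{ij}(z)$, $i\le j$, have nonzero Wronskian. This is an open and dense condition on a finite jet of $A$.

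Kakeya sets of such phases therefore have Hausdorff dimension at least $1+\frac{\sqrt5-1}2(n-1)$. Some genericity is needed, since Bourgain \cite{B} found phases in odd dimensions with Kakeya sets of dimension $\frac{n+1}2$. Conditions of finite order similar to (N2) appear in \cite{DGGZ}. Guo, Liu and Xi \cite{GLX} proved that generic phases in odd dimensions give dimension $\frac{n+1}2+d_n$ for some $d_n>0$.

\subsection{A counterexample for dense families}
Conjecture~\ref{conj} cannot hold in its whole range.

\begin{theorem}\label{thm:counter}
Let $n\ge7$, $t=2-\frac2d$, $\frac2d\le s<\frac n{3d}$ and $\kappa=\frac n{3d}-s$. For small $\delta$ there are a $\delta$-separated set $\cT$ of straight $\delta$-tubes and $(\delta,s,O(1))$-sets $Y(T)\subset T$ such that
\[
\Big|\bigcup_{T\in\cT}Y(T)\Big|_\delta\lesssim\delta^{-s-d+\kappa},
\]
and such that, for every $E$, the set $\cT$ satisfies the $t$-Frostman polynomial Wolff axiom with error $O_E(\log^3(1/\delta))$ and complexity $E$.
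\end{theorem}

Here $s+t\ge2$, so the conjecture predicts the exponent $s+d$. The example places the arithmetic structure of Wolff's lattice construction \cite{W2} in the function $|y|^2$ rather than in the coordinates of $y$. It says nothing about $t\le1$.

\subsection{Roadmap}
Put $\gamma=1-\theta$. We show by induction on the number of tubes that a typical point lies in at most about $|\cT|^\gamma$ of them. Bounds of this form also drive the induction in \cite{WZ,GWZ}. Our argument is a broad--narrow dichotomy in the spirit of Bourgain and Guth \cite{BG}. The new feature is the narrow step, in which we apply polynomial partitioning to the parameter space $\R^{2d}$ at all resolutions between $\delta$ and $1$.

Suppose that at resolution $\delta^u$ the parameters are Zariski dense in a variety of dimension $e(u)$. A polynomial of degree $D$ then splits $\cT$ into $D^{e(u)}$ equal parts.
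\begin{itemize}
\item If, for some $u$, the tubes through a point lie within $\delta^u$ of a set of dimension less than $\gamma e(u)$, they occupy few of these parts and the induction closes.
\item Otherwise the varieties have large fibres over points. The polynomial Wolff axiom then gives $|\cT|^{1/t}\lessapprox\delta^{-\theta\int e}$, once $\cT$ has been thinned to at most $\delta^{-td}$ tubes.
\item In that case the directions through a point also span a large convex set. A multilinear Kakeya estimate for fractal shadings gives $|\bigcup Y(T)|_\delta\gtrapprox\delta^{-s-s\gamma\int e}$.
\end{itemize}
By \eqref{eq:theta}, the last two bounds combine to $|\bigcup Y(T)|_\delta\gtrapprox\delta^{-s}|\cT|^\theta$.

Polynomial partitioning is due to Guth and Katz \cite{GK}, and its use with bounded degree to Solymosi and Tao \cite{ST}. Partitioning a parameter space is familiar in discrete incidence geometry. Unlike the planar theorem, our proof uses no sum-product input.

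\subsection{Structure of the paper}
Section~\ref{sec:prelim} fixes notation and lists the results we quote. Section~\ref{sec:maps} contains three lemmas on semialgebraic maps. In Section~\ref{sec:main} we state the main estimate and prove it assuming Lemma~\ref{lem:broad}, which is proved in Section~\ref{sec:broad}. Theorems~\ref{thm:main} and~\ref{thm:curved} are deduced in Section~\ref{sec:deduce}, and Theorem~\ref{thm:counter} is proved in Section~\ref{sec:counter}.

\section{Preliminaries}\label{sec:prelim}

We take $\delta\in2^{-\N}$. The symbol $|\cdot|$ denotes cardinality for finite sets and Lebesgue measure otherwise. We write $A\lesssim B$ for $A\le CB$. The constant may depend on dimensions, complexities and other fixed parameters, but never on $\delta$ or on the tubes. For $I\subset\{1,\dots,L\}$ and $x\in\R^L$, let $x_I\in\R^I$ be the coordinate projection of $x$.

\subsection{Semialgebraic sets}
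A set has \emph{complexity at most $E$} if it is a union of at most $E$ sets, each defined by at most $E$ polynomial equations and inequalities of degree at most $E$. The complexity of a map is that of its graph. We freely use the following facts from \cite{BCR}.
\begin{itemize}
\item First-order formulas define semialgebraic sets, and semialgebraic surjections have semialgebraic sections.
\item Semialgebraic sets and maps are $C^1$ outside a semialgebraic subset of lower dimension.
\item A nonempty semialgebraic set $S$ has finitely many components, satisfies $\dim(\overline S\setminus S)<\dim S$, and lies in a real variety of dimension $\dim S$.
\end{itemize}
The complexities and numbers of components produced are bounded in terms of the original complexity and the ambient dimension. We also need the following four facts.

\begin{itemize}
\item[(F1)] If $h:O\to\R^d$ is semialgebraic and $C^1$ on an open set $O\subset\R^d$, then $\int_O|\det Dh|\lesssim|h(O)|$. This is the area formula, since each regular point of a fibre is a component of that fibre.
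\item[(F2)] A semialgebraic subset of a $\delta$-ball in $\R^d$ with measure at least $\lambda\delta^d$ contains a ball of radius $\gtrsim\lambda\delta$. This follows from Wongkew's bound \cite{Wo} for neighbourhoods of its boundary.
\item[(F3)] Given a finite multiset in $\R^L$ and $D\ge2$, there is a nonzero polynomial of degree at most $D$ such that each of its \emph{cells} contains at most a fraction $C_LD^{-L}$ of the multiset \cite{GK}. Cells are the components of the complement of the zero set. After adding a linear factor, we may assume that the polynomial vanishes at the origin.
\item[(F4)] A semialgebraic set of dimension at most $k$ and complexity at most $E$ in $\R^L$ meets at most $C(L,E)D^k$ cells of a polynomial of degree at most $D$ \cite[Theorem A.2]{ST}.
\end{itemize}

If $Z\subset\R^I$ is a nonempty proper algebraic set, then $x\mapsto\dist(x_I,Z)$ is semialgebraic and $1$-Lipschitz. Outside a closed semialgebraic null set it is positive and $C^1$, and its gradient is a unit vector supported in $I$. The next lemma selects independent vectors among such gradients.

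\begin{lemma}\label{lem:triangular}
Let $0\le q<L$. For each $I\subset\{1,\dots,L\}$ with $|I|>q$, let $\zeta_I\in\R^L$ be a unit vector supported in $I$. Then there are sets $I_L,\dots,I_{q+1}$ with $|I_l|=l$ and
\[
|\zeta_{I_L}\wedge\dots\wedge\zeta_{I_{q+1}}|\ge L^{-L/2}.
\]
\end{lemma}

\begin{proof}
Start with $I_L=\{1,\dots,L\}$. Obtain $I_{l-1}$ from $I_l$ by deleting an index where $\zeta_{I_l}$ has an entry of largest absolute value. The minor on the deleted indices is triangular, and its diagonal entries have size at least $L^{-1/2}$.
\end{proof}

\subsection{Polynomial families of curves}

\begin{definition}
An \emph{$(m,K)$-family}, with $m,K\ge1$, consists of an open cube $Q\subset[-2,2]^{2d}$, a dyadic interval $J\subset[0,1]$ and a polynomial map $(x,z)\mapsto\pi_z(x)\in\R^d$ of degree at most $m$. With $\xi_z=\partial_z\pi_z$, we require that on $Q\times J$
\begin{equation}\label{eq:family}
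|\xi_z(x)|\le K,\qquad K^{-1}|v|\le|D\pi_z(x)v|+|D\xi_z(x)v|\le K|v|\quad(v\in\R^{2d}).
\end{equation}
Put $\Pi(x,z)=(\pi_z(x),z)$. If $B(x,\delta)\subset Q$, the \emph{$\delta$-tube} with parameter $x$ is
\[
T=\{(y,z):z\in J,\ |y-\pi_z(x)|\le\delta\},
\]
and we write $x=x_T$.
\end{definition}

Straight tubes come from the $(2,O(1))$-family $\pi_z(a,b)=b+za$.

\section{Semialgebraic maps}\label{sec:maps}

In this section all sets and maps are semialgebraic of bounded complexity. The first lemma is a variant of Yomdin's quantitative Sard theorem \cite{Y}.

\begin{lemma}\label{lem:sard}
Let $W\subset\R^{2d}$ be open, let $\Phi:W\to[-1,1]^L$ be a $C^1$ immersion, and put $P_x=\{v:|D\Phi(x)v|\le1\}$. Let $f:\R^{2d}\to\R^d$ be polynomial. If $S\subset W$ and $|Df(x)P_x|\le V$ for all $x\in S$, then $|f(S)|\lesssim V$.
\end{lemma}

\begin{proof}
Choose a section $h:f(S)\to S$ of $f$. It is $C^1$ on an open set $O$ of full measure in $f(S)$. For $y\in O$ we have $Df(h(y))Dh(y)=\mathrm{Id}$, so
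\[
\{u\in\R^d:|D(\Phi\circ h)(y)u|\le1\}\subset Df(h(y))P_{h(y)}.
\]
The ellipsoid on the left thus has volume at most $V$. Hence some $d\times d$ minor of $D(\Phi\circ h)(y)$ has size $\gtrsim1/V$. By (F1), the integral over $O$ of the absolute value of each minor is $O(1)$.
\end{proof}

\begin{lemma}\label{lem:thin}
Let $W\subset\R^{2d}$ be open and bounded, let $\Phi:W\to[-1,1]^L$ be $C^1$, and let $f:\R^{2d}\to\R^d$ be polynomial. Let $k\ge1$ and $S\subset W\cap f^{-1}(y)$. Suppose that for each $x\in S$, every $k$-dimensional subspace of $\ker Df(x)$ contains a unit vector $v$ with $|D\Phi(x)v|\ge1/r$. Then every finite subset of $S$ lies within distance $O(r)$ of a semialgebraic set of dimension less than $k$ and bounded complexity.
\end{lemma}

\begin{proof}
Suppose that $\dim S=l\ge k$, and let $X\subset S$ be finite. We find $S'\subset S$ of bounded complexity and dimension less than $l$ such that $X$ lies within $4Lr$ of $S'$. Iterating this at most $2d$ times proves the lemma.

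The tangent spaces of $S$ lie in $\ker Df$. We can therefore partition $S$ into a set $S_0$ of dimension less than $l$ and $l$-dimensional $C^1$ submanifolds $S_1,\dots,S_L$, some possibly empty, such that the gradient of $\Phi_i$ along $S_i$ has length at least $1/(Lr)$. The set $\partial S_i=\overline{S_i}\setminus S_i$ is closed. Choose $\tau>0$ so that, for each $i\ge1$, the points of $X\cap S_i$ have distance more than $\tau$ from $\partial S_i$ and
\[
S_i'=\{x\in S_i:\dist(x,\partial S_i)=\tau\}
\]
has dimension less than $l$. The second requirement excludes only finitely many $\tau$.

For $x_0\in X\cap S_i$, minimize $\Phi_i(x)+|x-x_0|/(2Lr)$ over the compact set $\{x\in S_i:\dist(x,\partial S_i)\ge\tau\}$. A minimizer lies within $4Lr$ of $x_0$. By the gradient bound it is not an interior point, so it belongs to $S_i'$. Take $S'=S_0\cup S_1'\cup\dots\cup S_L'$.
\end{proof}

The last lemma is a form of the Jacobian argument of Katz and Rogers \cite{KR}.

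\begin{lemma}\label{lem:jacobian}
Consider an $(m,K)$-family, an interval $I\subset J$ and a linear surjection $g:\R^{2d}\to\R^d$. Suppose that $\int_I|\det(D\pi_z(x)R)|\,dz\ge\kappa$ for every $x\in Q$ and every linear right inverse $R$ of $g$. Then every $S\subset Q$ satisfies
\[
\kappa|g(S)|\lesssim\int_I|\pi_z(S)|\,dz.
\]
\end{lemma}

\begin{proof}
Choose a section $h:g(S)\to S$ of $g$. Almost everywhere, $Dh$ is a right inverse of $g$. Apply (F1) to $\pi_z\circ h$ and integrate in $z$.
\end{proof}

\section{Main estimate for polynomial families}\label{sec:main}

Theorems~\ref{thm:main} and~\ref{thm:curved} both follow from the next statement. Its hypothesis is modelled on \cite{GZ} and passes to subsets of $\cT$.

\begin{theorem}\label{thm:discrete}
Let $s\in(0,1]$, $t\in(0,2]$, $N\ge0$ and $\eps\in(0,1)$. There is $\eta=\eta(n,s,t,N,\eps)>0$ such that for all $m,K$ there are $E$ and $\delta_0>0$ with the following property. Let $\delta<\delta_0$, and let $\cT$ be a set of at most $\delta^{-3d}$ $\delta$-tubes from an $(m,K)$-family. Suppose that
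\begin{equation}\label{eq:wolff}
|\{T\in\cT:|T\cap U|\ge\lambda\delta^d\}|\le\delta^{-\eta}\lambda^{-N}(1+\delta^{-d}|U|)^t
\end{equation}
for all $\lambda\in(0,1]$ and all $U\subset\R^n$ of complexity at most $E$. If $Y(T)\subset T$ are $(\delta,s,\delta^{-\eta})$-sets, then
\[
\Big|\bigcup_{T\in\cT}Y(T)\Big|_\delta\gtrsim\delta^{-s+\eps}|\cT|^{\theta(s,t)}.
\]
\end{theorem}

In this section and the next we use the parameters
\[
\gamma=1-\theta,\quad M=\Big\lceil\frac{100n}{\eps}\Big\rceil,\quad\Delta=\delta^{1/M},\quad\beta=\frac{st}{10(N+1)M},\quad\eta=\frac\beta2,\quad\alpha=\frac\beta{5d}.
\]
We take $\delta$ small enough that any fixed negative power of $\delta$ absorbs the implicit constants.

\subsection{Incidence measures and broad points}
Let $\sigma_T$ be normalized Lebesgue measure on the union of the dyadic $\delta$-intervals of $J$ that meet the projection of $Y(T)$ to the $z$-axis. Then
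\begin{equation}\label{eq:frostman}
\sigma_T(I)\lesssim\delta^{-\eta}|I|^s\quad\text{for every interval }I.
\end{equation}
Put $B_T=B(x_T,\delta/K)$, so that $\Pi(B_T\times J)\subset T$. Let $\omega_T$ be the product of normalized Lebesgue measure on $B_T$ with $\sigma_T$. By \eqref{eq:family}, the map $(\pi_z,\xi_z)$ has Jacobian $\gtrsim1$ and bounded multiplicity, and it sends $B_T$ into a $\delta$-ball. Hence
\begin{equation}\label{eq:push}
\pi_z\text{ sends normalized Lebesgue measure on $B_T$ to a measure of density}\lesssim\delta^{-d}.
\end{equation}

Let $\mu$ be $\delta^{s-n}$ times Lebesgue measure on $\R^n$, and let $F_T$ be the density of $\Pi_*\omega_T$ with respect to $\mu$. By \eqref{eq:push}, $F_T\lesssim\delta^{-s}\sigma_T(I)$ above each dyadic $\delta$-interval $I$. For $G\subset\cT$ put $\omega_G=\sum_{T\in G}\omega_T$ and $F_G=\sum_{T\in G}F_T$. Then
\begin{equation}\label{eq:F}
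\int F_G\,d\mu=|G|,\qquad F_G\lesssim\delta^{-\eta}|G|,\qquad|\{F_G\ge A\}|_\delta\lesssim\delta^{-s}|G|/A.
\end{equation}

Fix $G'\subset\cT$ and integers $0\le k_1\le\dots\le k_{M-1}$. Disintegrate $\omega_{G'}$ along $\Pi$ into probability measures $\omega^p$ on the fibres $\Pi^{-1}(p)$. We call $p$ \emph{$j$-narrow} if there is an affine subspace $H\subset\R^d$ with $0\le\dim H<k_j$ and
\begin{equation}\label{eq:narrow}
\omega^p\{(x,z):\dist(\xi_z(x),H)<\Delta^{j+1}\}>\tfrac12.
\end{equation}
We call $p$ \emph{broad} if it is $j$-narrow for no $j$. The next lemma plays the role of the multilinear Kakeya theorem \cite{BCT,Gu}.

\begin{lemma}\label{lem:broad}
Let $\bk=\sum_jk_j$. If $X$ is a measurable set of broad points with $\omega_{G'}(\Pi^{-1}X)\ge\delta^\beta|G'|>0$, then
\[
|X|_\delta\ge\delta^{-s}\Delta^{4n-s\bk}.
\]
\end{lemma}

\subsection{The induction}

\begin{proof}[Proof of Theorem~\ref{thm:discrete} assuming Lemma~\ref{lem:broad}]
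We prove by induction on $|G|$ that every $G\subset\cT$ satisfies
\begin{equation}\label{eq:claim}
\int F_G^{1+\alpha}\,d\mu\le\cM(G):=\delta^{-\alpha\eps}|G|^{1+\alpha\gamma}.
\end{equation}
By H\"older's inequality, this gives $\mu\{F_\cT>0\}\ge\delta^\eps|\cT|^\theta$. The theorem follows, since $F_\cT$ is supported within $O(\delta)$ of $\bigcup Y(T)$ and a $\delta$-cube has $\mu$-measure $\delta^s$.

If $|G|\le\delta^{-\eps/2}$, then \eqref{eq:claim} follows from \eqref{eq:F}. So assume that $|G|>\delta^{-\eps/2}$ and that \eqref{eq:claim} holds for all smaller sets.

\medskip
\noindent\textbf{Step 1. Partitioning the parameter space.}
We use constants $2=D_0<D_1<\dots<D_{2dM}$. Each is chosen in Step 2 in terms of the previous one, independently of $G$ and $\delta$.

For each $i$ and each nonempty $I\subset\{1,\dots,2d\}$, apply (F3) with degree $D_i$ to the multiset $\{(x_T)_I:T\in G\}$. Let $Z_{i,I}$ be the zero set, and put $\phi_{i,I}(x)=\dist(x_I,Z_{i,I})$. For $T\in G$ and $1\le j\le M-1$, choose a set $I_{i,j}(T)$ of largest cardinality among those $I$ with
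\[
\phi_{i,I}(x_T)>\Delta^j.
\]
If there is no such $I$, put $I_{i,j}(T)=\emptyset$. The array $(I_{i,j}(T))_{i,j}$ is the \emph{type} of $T$. There are at most $C_*=2^{2dM(2dM+1)}$ types.

Call a function $F\ge0$ \emph{acceptable} if $\int F^{1+\alpha}\,d\mu\le(2MC_*)^{-2}\cM(G)$. Let $G'$ be the set of tubes of one type. By the triangle inequality, it suffices to bound $F_{G'}$ almost everywhere by a sum of at most $2M$ acceptable functions. By \eqref{eq:F} and $|G|\le\delta^{-3d}$, a function $F\le F_G$ is acceptable if either
\begin{equation}\label{eq:acceptable}
\int F\,d\mu\le2\delta^\beta|G|\qquad\text{or}\qquad F\le\delta^{-\eps/2}|G|^\gamma.
\end{equation}

The sums $\sum_j|I_{i,j}|$ are integers in $[0,2d(M-1)]$, so they cannot decrease strictly at every $i$. Fix $i<2dM$ with $\sum_j|I_{i+1,j}|\ge\sum_j|I_{i,j}|$, and write
\[
\bar e_j=|I_{i,j}|,\qquad e_j=|I_{i+1,j}|,\qquad k_j=\lceil\gamma e_j\rceil,\qquad\be=\sum_je_j,\qquad\bk=\sum_jk_j.
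\]
The three sequences are nondecreasing in $j$, and $\sum_j\bar e_j\le\be\le\bk/\gamma$. We use the polynomials of degree $D_{i+1}$ to split $G'$, and those of degree $D_i$ to describe where its parameters lie.

\medskip
\noindent\textbf{Step 2. Thin sets are acceptable.}
For measurable $\Omega\subset Q\times J$, let $F_\Omega$ be the $\mu$-density of $\Pi_*(\omega_{G'}|_\Omega)$. Call $\Omega$ \emph{$j$-thin} if, for every $p=(y,z)$, every finite subset of
\[
\Omega_p=\{x:(x,z)\in\Omega,\ \pi_z(x)=y\}
\]
lies within $\Delta^j/2$ of a semialgebraic set of dimension less than $k_j$ and complexity at most $E_i$. Here $E_i$ is the bound supplied by Lemma~\ref{lem:thin} in Steps 4 and 5. It depends only on $d$, $m$ and $D_i$. If $k_j=0$, only the empty set is $j$-thin.

We claim that $F_\Omega$ is acceptable when $\Omega$ is $j$-thin. We may assume $k_j\ge1$, so that $I=I_{i+1,j}$ is nonempty. Put $D=D_{i+1}$. For a cell $O$ of $\R^I\setminus Z_{i+1,I}$, let $G_O=\{T\in G':(x_T)_I\in O\}$. These sets partition $G'$, and $|G_O|\le CD^{-e_j}|G|<|G|$ when $D$ is large.

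Fix $p$. Choose one point from each nonempty set $B_T\cap\Omega_p$ with $T\in G'$, and let $S$ be the semialgebraic set that thinness provides for these points. For each such $T$ there is $x'\in S$ with $|x'-x_T|<\Delta^j$. Since $\phi_{i+1,I}(x_T)>\Delta^j$, the points $x'_I$ and $(x_T)_I$ lie in the same cell. By (F4), applied to the projection of $S$, these tubes belong to at most $C_iD^{k_j-1}$ of the sets $G_O$, where $C_i=C(d,E_i)$. No other tubes contribute to $F_\Omega(p)$. H\"older's inequality and the induction hypothesis give
\[
\int F_\Omega^{1+\alpha}\,d\mu\le(C_iD^{k_j-1})^\alpha\sum_O\cM(G_O)\le(CC_iD^{k_j-1-\gamma e_j})^\alpha\cM(G).
\]
We have $\lceil\gamma e\rceil-1-\gamma e<0$ for each of the finitely many possible values $e$ of $e_j$. So the claim holds if $D_{i+1}$ is large enough in terms of $D_i$.

\medskip
\noindent\textbf{Step 3. Applying the Wolff axiom.}
For $1\le l\le2d$, let $j_l=|\{j:\bar e_j<l\}|$ and $w_l=C\Delta^{j_l}$, with $C=C(d)$ large. If $T\in G'$ and $x\in B_T$, then $\phi_{i,I}(x)<w_{|I|}$ for all nonempty $I$. For $j_{|I|}\ge1$ this follows from the maximality of $I_{i,j}$ at $j=j_{|I|}$. For $j_{|I|}=0$ it follows from $0\in Z_{i,I}$.

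Let $W$ be the open set of $x\in Q$ near which every $\phi_{i,I}$ is $C^1$ and satisfies $0<\phi_{i,I}<w_{|I|}$. Then $W\times J$ has full $\omega_{G'}$-measure. On $W$ define
\[
\Phi=(\phi_{i,I}/w_{|I|})_{I\ne\emptyset},\qquad P_x=\{v:|D\Phi(x)v|\le1\}.
\]
By Lemma~\ref{lem:triangular} with $q=0$, the map $\Phi$ is an immersion, and
\begin{equation}\label{eq:volP}
|P_x|\lesssim\prod_lw_l\lesssim\Delta^{\sum_j(2d-\bar e_j)}\le\delta^{2d}\Delta^{-2d-\be}.
\end{equation}
Also, $P_x$ contains a ball of radius $\gtrsim\delta$. Put
\[
V=\delta^d\Delta|G|^{1/t},\qquad\cB=\{(x,z)\in W\times J:|D\pi_z(x)P_x|\le V\},\qquad U=\Pi(\cB).
\]
The complexities of $\cB$ and $U$ are bounded in terms of $d$, $m$ and $D_i$. We take $E$ larger than these bounds for all $i$. Lemma~\ref{lem:sard}, applied for each $z$, gives $|U|\lesssim V$.

Suppose that $\omega_T(\cB)\ge\delta^\beta$. For at least a fraction $\delta^\beta/2$ of the points $x\in B_T$, the set $\{z:(x,z)\in\cB\}$ has $\sigma_T$-measure at least $\delta^\beta/2$. This set is a union of $O(1)$ intervals, so by \eqref{eq:frostman} its length is $\gtrsim\delta^{(\beta+\eta)/s}$. Now \eqref{eq:push} gives $|T\cap U|\ge\delta^{3\beta/s}\delta^d$. Since $\Delta^t|G|\ge1$, hypothesis \eqref{eq:wolff} bounds the number of such tubes by
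\[
O(1)\,\delta^{-\eta-3N\beta/s}\Delta^t|G|\le\delta^\beta|G|.
\]
Hence $\omega_{G'}(\cB)\le2\delta^\beta|G|$, and $F_\cB$ is acceptable by \eqref{eq:acceptable}.

The rest of the proof depends on whether
\begin{equation}\label{eq:dichotomy}
|G|^\theta\le\Delta^{-s\bk-6n}.
\end{equation}

\medskip
\noindent\textbf{Step 4. The case where \eqref{eq:dichotomy} fails.}
Let $\cN_j$ be the set of $(x,z)\in W\times J$ such that every $k_j$-dimensional subspace of $\ker D\pi_z(x)$ contains a unit vector $v$ with $|D\Phi(x)v|\ge\Delta^{-j-1}$. This set is empty if $k_j=0$. It is $j$-thin by Lemma~\ref{lem:thin}. So it suffices to show that $\cB,\cN_1,\dots,\cN_{M-1}$ cover $W\times J$.

Suppose that $(x,z)$ lies in none of these sets. By \eqref{eq:family}, $\ker D\pi_z(x)$ has dimension $d$, so $k_j\le d$ for all $j$. Let $\nu_1\ge\dots\ge\nu_d$ be the semi-axes of $P_x\cap\ker D\pi_z(x)$. Then $\nu_l\ge\Delta^{j+1}$ whenever $l\le k_j$, and $\nu_l\gtrsim\delta$ for all $l$. With $n_l=|\{j:k_j\ge l\}|$, this gives $\nu_l\gtrsim\delta\Delta^{1-n_l}$. Since $\sum_ln_l=\bk$,
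\[
\delta^d\Delta^{d-\bk}\,V\lesssim|P_x\cap\ker D\pi_z(x)|\cdot|D\pi_z(x)P_x|\lesssim|P_x|.
\]
Comparing with \eqref{eq:volP} and using $\be-\bk\le\theta\bk/\gamma$, we get
\[
|G|^{1/t}\le\Delta^{-\theta\bk/\gamma-3n}.
\]
Raise this to the power $t\theta\le2$. Since $t\theta^2/\gamma=s$, we obtain \eqref{eq:dichotomy}, a contradiction.

\medskip
\noindent\textbf{Step 5. The case where \eqref{eq:dichotomy} holds.}
Define narrow and broad points using $G'$ and $(k_j)$. For each $j$-narrow point $p$, choose $H(p)$ satisfying \eqref{eq:narrow}. We can take it from a fixed countable dense set of subspaces, and so choose it measurably. Let $\Omega_j$ be the set of $(x,z)$ for which $p=\Pi(x,z)$ is $j$-narrow and $\dist(\xi_z(x),H(p))<\Delta^{j+1}$. Then $F_{G'}\le2F_{\Omega_j}$ at almost every $j$-narrow point.

The set $\Omega_j$ is $j$-thin. To see this, fix a $j$-narrow $p=(y,z)$, and let $\Psi(x)$ be $\Delta^{-j-1}$ times the difference between $\xi_z(x)$ and its nearest point in $H(p)$. By \eqref{eq:family}, $|D\xi_z(x)v|\ge|v|/K$ on $\ker D\pi_z(x)$. Since $k_j>\dim H(p)$, each $k_j$-dimensional subspace of this kernel contains a unit vector $v$ with $D\xi_z(x)v$ orthogonal to $H(p)$. So Lemma~\ref{lem:thin} applies to $\Psi$ on $\{x\in Q:|\Psi(x)|<1\}$, with $r=K\Delta^{j+1}$.

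It remains to treat the broad points. Let $X$ be the set of broad points where $F_{G'}\ge\delta^{-\eps/2}|G|^\gamma$. By \eqref{eq:F},
\[
|X|_\delta\lesssim\delta^{-s+\eps/2}|G|^\theta.
\]
If $\int_XF_{G'}\,d\mu\ge\delta^\beta|G|$, then Lemma~\ref{lem:broad} and \eqref{eq:dichotomy} give
\[
|X|_\delta\ge\delta^{-s}\Delta^{10n}|G|^\theta\ge\delta^{-s+\eps/10}|G|^\theta,
\]
which is impossible. So the restriction of $F_{G'}$ to $X$ satisfies the first condition in \eqref{eq:acceptable}. Its restriction to the other broad points satisfies the second. Together with two copies of each $F_{\Omega_j}$, this bounds $F_{G'}$ by $2M$ acceptable functions and closes the induction.
\end{proof}

\section{Proof of Lemma~\ref{lem:broad}}\label{sec:broad}

We partition $X$ repeatedly by polynomials of bounded degree. A curve is nearly tangent to a zero set at most of the shaded points where it is close to that zero set. At a broad point this cannot happen for many independent zero sets, so the partition continues in many variables. Tangency is used in a related way in \cite{HRZ,Z}.

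\begin{proof}
We have $k_j\le d$ for all $j$, since otherwise there are no broad points. Put $k_0=0$. Let $D$ be a large constant, fixed in Step 4.

\medskip
\noindent\textbf{Step 1. A tree of cells.}
We construct a tree whose nodes are sets of dyadic $\delta$-cubes. The root consists of the cubes meeting $X$. Given a node $\cC$ and a nonempty $I\subset\{1,\dots,n\}$, apply (F3) with degree $D$ to the projections to $\R^I$ of the centres of the cubes in $\cC$. Let $Z_{\cC,I}$ be the zero set, and put $\psi_{\cC,I}(p)=\dist(p_I,Z_{\cC,I})$.

Label each cube of $\cC$ by a set $I$ of largest cardinality for which its projection misses $Z_{\cC,I}$, or by $\emptyset$ if there is none. Two cubes belong to the same child of $\cC$ if they have the same label and, when the label is nonempty, project into the same cell. Then, with $C=C(n)\ge1$:
\begin{itemize}
\item[(a)] a child with label $I$ has at most $(C/D)^{|I|}|\cC|$ cubes;
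\item[(b)] on a cube whose label has $q$ elements, $\psi_{\cC,I}\le n\delta$ for all $I$ with $|I|>q$.
\end{itemize}

Say that a curve $z\mapsto\Pi(x,z)$ \emph{visits} a node if it meets one of its cubes. Along the curve, a polynomial of degree $D$ either vanishes identically or has at most $mD$ zeros. So the curve visits at most $C_1D$ children of each node, where $C_1=2^{n+1}m$. It therefore visits at most $(C_1D)^l$ nodes of depth $l$. Put
\[
\rho_l=\big(\delta^{3\beta}(C_1D)^{-l}\big)^{1/s}.
\]
Note that $\rho_0\ge\Delta$. We only consider the $O(\log(1/\delta))$ depths with $\rho_l\ge\delta$.

\medskip
\noindent\textbf{Step 2. Transversal incidences are rare.}
Call $(x,z)$ \emph{transversal} if there are a depth $l$, a node $\cC$ of depth $l$ visited by the curve of $x$, and a nonempty set $I$, such that $\psi=\psi_{\cC,I}$ is $C^1$ near $p=\Pi(x,z)$ and
\[
\psi(p)\le n\delta,\qquad|\nabla\psi(p)\cdot(\xi_z(x),1)|\ge\delta/\rho_l.
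\]
For fixed $x$, $\cC$ and $I$, these conditions define a union of $O(1)$ intervals of $z$, some possibly single points. On each interval, the function $\psi(\Pi(x,z))$ takes values in $[0,n\delta]$ and has a continuous derivative of size at least $\delta/\rho_l$. So each interval has length at most $n\rho_l$. By \eqref{eq:frostman}, the transversal pairs have $\omega_T$-measure at most
\[
O(1)\sum_l(C_1D)^l\delta^{-\eta}\rho_l^s\lesssim\delta^{3\beta-\eta}\log(1/\delta)
\]
for each $T$. Their $\omega_{G'}$-measure is thus at most $\delta^{2\beta}|G'|$.

On the other hand, $\omega_{G'}(\Pi^{-1}X)\ge\delta^\beta|G'|$, and $\Pi_*\omega_{G'}$ is absolutely continuous. So we can fix $p\in X$ such that the transversal pairs have $\omega^p$-measure less than $\frac12$, and all the functions $\psi_{\cC,I}$ are positive and $C^1$ near $p$.

\medskip
\noindent\textbf{Step 3. The labels at $p$ are large.}
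Let $\cC$ be the node of depth $l$ containing the cube of $p$, and let $q_l$ be the cardinality of the label of this cube in $\cC$. We claim that, for $0\le j\le M-1$,
\begin{equation}\label{eq:label}
\rho_l\ge\delta\Delta^{-j-2}\quad\Longrightarrow\quad q_l\ge1+k_j.
\end{equation}
This is clear if $q_l=n$. Otherwise, by (b), every pair $(x,z)\in\Pi^{-1}(p)$ that is not transversal satisfies
\[
|\nabla\psi_{\cC,I}(p)\cdot(\xi_z(x),1)|\le\Delta^{j+2}\quad\text{whenever }|I|>q_l.
\]
By Lemma~\ref{lem:triangular}, all these vectors $(\xi_z(x),1)$ lie within $O(\Delta^{j+2})$ of a single linear subspace $V\subset\R^n$ of dimension $q_l$. They have bounded length and last coordinate $1$. It follows that $H=\{u:(u,1)\in V\}$ is a nonempty affine subspace of dimension $q_l-1$, and that $\dist(\xi_z(x),H)\lesssim\Delta^{j+2}$. In particular $q_l\ge1$. For $j\ge1$, the subspace $H$ satisfies \eqref{eq:narrow}. Since $p$ is broad, $q_l-1\ge k_j$. This proves \eqref{eq:label}.

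\medskip
\noindent\textbf{Step 4. Counting cubes.}
For each $0\le j\le M-4$, the number of depths $l$ with $\delta\Delta^{-j-2}\le\rho_l<\delta\Delta^{-j-3}$ is at least $s\log(1/\Delta)/\log(C_1D)-1$. The nodes containing the cube of $p$ are nonempty, so (a) and \eqref{eq:label} give
\[
\log|X|_\delta\ge\log(D/C)\Big(\frac{s\log(1/\Delta)}{\log(C_1D)}-1\Big)\sum_{j=0}^{M-4}(1+k_j).
\]
The sum lies between $M+\bk-3n$ and $nM$. Choose $D$ with $\log(D/C)/\log(C_1D)\ge1-\frac1{2nM}$. For small $\delta$ we obtain $\log|X|_\delta\ge s(M+\bk-4n)\log(1/\Delta)$, which proves the lemma.
\end{proof}

\section{Straight tubes and smooth curves}\label{sec:deduce}

To verify \eqref{eq:wolff}, we first pass from tubes that meet $U$ substantially to curves that stay near $U$ over an interval.

\begin{lemma}\label{lem:interval}
Consider an $(m,K)$-family, a semialgebraic set $U\subset\R^n$ of bounded complexity, and $\lambda\in(0,1]$. There are $O(1/\lambda)$ intervals $I\subset J$ of length comparable to $\lambda$, and semialgebraic sets $S_I\subset Q$ of bounded complexity, such that
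\[
\int_I|\pi_z(S_I)|\,dz\lesssim\lambda^{-d}|U|,
\]
and such that every $\delta$-tube with $|T\cap U|\ge\lambda\delta^d$ satisfies $B(x_T,\delta)\subset S_I$ for some $I$.
\end{lemma}

\begin{proof}
Write $U_z$ and $T_z$ for the slices at height $z$. With $c$ small, let $U'_z$ be the set of points within $(K+1)\delta$ of the centre of a ball of radius $c\lambda\delta$ contained in $U_z$. A covering argument gives $|U'_z|\lesssim\lambda^{-d}|U_z|$. For an interval $I\subset J$ put
\[
S_I=\{x\in Q:\pi_z(x)\in U'_z\text{ for all }z\in I\}.
\]
This gives the integral bound.

If $|T\cap U|\ge\lambda\delta^d$, then $|T_z\cap U_z|\ge\lambda\delta^d/2$ for a set of $z$ of measure $\gtrsim\lambda$. For these $z$, (F2) shows that $\pi_z(B(x_T,\delta))\subset U'_z$. The set of $z\in J$ with this last property is a union of $O(1)$ intervals. It therefore contains an interval from a fixed grid of mesh comparable to $\lambda$.
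\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Taking $U$ to be a tube shows that $|\cT|\gtrsim\delta^{\eta-td}$. Keep each tube independently with probability $\min\{1,\delta^{-td}/|\cT|\}$. As $U$ ranges over the sets of complexity at most $E$, there are only $\delta^{-O(1)}$ distinct sets $\{T\in\cT:T\subset U\}$. This follows from quantifier elimination and the polynomial bound for the number of sign patterns \cite{Wa}. By Chernoff's inequality, we obtain $\cT'\subset\cT$ with $|\cT'|\gtrsim\delta^{\eta-td}$ and
\begin{equation}\label{eq:sample}
|\{T\in\cT':T\subset U\}|\lesssim\delta^{-\eta}(1+\delta^{-d}|U|)^t
\end{equation}
for all such $U$.

Now let $U$ have complexity at most $E_0$, let $\lambda\in(0,1]$, and take $I$ and $S_I$ from Lemma~\ref{lem:interval}. Let $z_0\in[0,1]$, and let $R$ be a right inverse of the linear map $\pi_{z_0}$. Then $\det(\pi_zR)$ is a polynomial in $z$ of degree at most $d$ that equals $1$ at $z_0$. The integral of its absolute value over $I$ is therefore $\gtrsim\lambda^{d+1}$. Lemma~\ref{lem:jacobian} gives $|\pi_{z_0}(S_I)|\lesssim\lambda^{-2d-1}|U|$.

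Hence $U_I=\Pi(S_I\times[0,1])$ has measure $\lesssim\lambda^{-2d-1}|U|$, and its closure contains every tube with $B(x_T,\delta)\subset S_I$. If $E$ is large in terms of $E_0$, we may apply \eqref{eq:sample} to $\overline{U_I}$ and sum over $I$. This shows that $\cT'$ satisfies \eqref{eq:wolff} for complexity $E_0$, with $N=1+t(2d+1)$ and with $2\eta$ in place of $\eta$.

Choose $\eta\le\eps/4$ and $E_0$ so that Theorem~\ref{thm:discrete} applies with $\eps/2$. It gives
\[
\Big|\bigcup_{T\in\cT}Y(T)\Big|_\delta\gtrsim\delta^{-s+\eps/2}|\cT'|^\theta\gtrsim\delta^{-s-\theta td+3\eps/4}.
\]
Finally, $\theta t=\frac12(\sqrt{s^2+4st}-s)$.
\end{proof}

In the next proof it matters that $\eta$ in Theorem~\ref{thm:discrete} is independent of the degree $m$.

\begin{proof}[Proof of Theorem~\ref{thm:curved}]
We may assume $\dim_H\Gamma>0$. Fix $0<s'<s$ and $0<\tau<\min\{\dim_H\Gamma,d\}$. By the Marstrand--Mattila projection theorem \cite{Ma}, some orthogonal projection $g:\R^{2d}\to\R^d$ has $\dim_Hg(\Gamma)>\tau$. By countable stability, there are a small compact box $Q_0\times J_0\subset Q\times J$, a set $\Gamma_0\subset\Gamma\cap Q_0$ and $c>0$ such that the Hausdorff contents satisfy
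\[
\cH^\tau_\infty(g(\Gamma_0))\ge c,\qquad\cH^{s'}_\infty\{z\in J_0:(\pi_z(x),z)\in F\}\ge c\quad(x\in\Gamma_0).
\]
After translations, $Q_0\subset[-1,1]^{2d}$ and $J_0\subset(0,1)$. By (N1), (N2) and compactness, there are $K$ and $N_0$ such that, near $Q_0\times J_0$, we have \eqref{eq:family} and
\begin{equation}\label{eq:finitetype}
\max_{0\le l\le N_0}|\partial_z^l\det(D\pi_z(x)|_V)|\ge K^{-1}\quad\text{for every $d$-dimensional subspace }V.
\end{equation}
Fix $\eps\in(0,1)$. Let $\eta$ be given by Theorem~\ref{thm:discrete} for $s'$, $t=1$ and $N=d+N_0+2$. Put $\eta'=\min\{\eta,\eps\}/(10d)$.

Consider a cover of $F$ by sufficiently small dyadic cubes, and let $F_\delta$ be the union of those of side $\delta$. By subadditivity of content, for some $\delta$ the two content bounds persist with $F_\delta$ in place of $F$, a subset of $\Gamma_0$ in place of $\Gamma_0$, and lower bounds $\gtrsim\log^{-2}(1/\delta)$. We may therefore select $\gtrsim\delta^{-\tau}\log^{-2}(1/\delta)$ parameters $x$ whose images under $g$ are $2\delta$-separated. By the discrete Frostman lemma \cite[Proposition A.1]{FO}, each of their curves contains a $(\delta,s',O(\log^2(1/\delta)))$-subset of $F_\delta$ lying above $J_0$.

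Pigeonhole over cubes and dyadic intervals of size comparable to $\delta^{\eta'}$. This leaves at least $\delta^{-\tau+\eps}$ parameters in the middle third of one cube $Q_1$, whose curves contain $(\delta,s',\delta^{-2\eta'})$-subsets of $F_\delta$ above one interval $J_1$. On $Q_1\times J_1$, replace $\pi$ by its Taylor polynomial of degree $m=N_0+2+\lceil2/\eta'\rceil$. The error is $O(\delta^2)$ in $C^{N_0+2}$. We obtain an $(m,2K)$-family that satisfies \eqref{eq:finitetype} with $2K$ in place of $K$. Its $\delta$-tubes with the selected parameters form a set $\cT$ and contain the chosen subsets of $F_\delta$.

Let $R$ be a right inverse of $g$. It does not decrease lengths, so the polynomial $\det(D\pi_z(x)R)$ also satisfies the lower bound in \eqref{eq:finitetype}. By equivalence of norms on polynomials of bounded degree, the integral of its absolute value over an interval $I\subset J_1$ is $\gtrsim|I|^{N_0+1}$. Lemmas~\ref{lem:interval} and~\ref{lem:jacobian} give $|g(S_I)|\lesssim\lambda^{-d-N_0-1}|U|$. The $\delta$-balls $g(B(x_T,\delta))$ are disjoint, so summing over $I$ gives \eqref{eq:wolff} with $t=1$.

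Theorem~\ref{thm:discrete} now yields $|F_\delta|_\delta\gtrsim\delta^{-s'-\theta(s',1)\tau+2\eps}$. Since the cover was arbitrary, $\dim_HF\ge s'+\theta(s',1)\tau-2\eps$. Let $\eps\to0$, $s'\to s$ and $\tau\to\min\{\dim_H\Gamma,d\}$.
\end{proof}

\begin{remark}
Straight lines fail (N2). For them we can take $g(a,b)=a$, since $\det(\pi_zR)$ is then monic of degree $d$, and no Taylor approximation is needed. So the conclusion of Theorem~\ref{thm:curved} holds for straight lines, with the dimension of the set of directions in place of $\dim_H\Gamma$.
\end{remark}

\section{The counterexample}\label{sec:counter}

We need two more known facts. Let $\sigma$ be normalized surface measure on $S^{d-1}$.
\begin{itemize}
\item[(F5)] Let $(u,u')$ be a uniformly distributed pair of unit vectors making a fixed angle, bounded away from $0$ and $\pi$. Then
\[
\mathbb P(u\in A,\ u'\in A')\lesssim(\sigma(A)\sigma(A'))^{1-1/d}.
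\]
This follows from the $L^{d/(d-1)}\to L^d$ bound for averages over hypersurfaces with nonvanishing rotational curvature, here geodesic spheres in $S^{d-1}$; see \cite[Chapter XI]{St}.
\item[(F6)] If $S\subset\R^d$ is semialgebraic, then each superlevel set of $\rho\mapsto\sigma\{u:\sqrt\rho\,u\in S\}$ is a union of boundedly many intervals, with a bound depending only on $d$ and the complexity of $S$. Indeed, volumes in a semialgebraic family are definable in $\R_{\mathrm{an},\exp}$ \cite{CLR}, which is o-minimal \cite{DM}.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
\textbf{Step 1. The construction.}
Let $k=\lfloor\delta^{-s}\rfloor$ and $h=\delta^{1-\kappa}$. Note that $\kappa+2s<1$. Define
\[
q(a,b)=(|a|^2,2a\cdot b,|b|^2),\qquad\Lambda=(hk^2\Z\times hk\Z\times h\Z)\cap\big([\tfrac12,1]\times[0,\tfrac14]\times[\tfrac12,1]\big).
\]
The set $q^{-1}(\Lambda)$ is a union of $O(d)$-orbits of dimension $2d-3$, at mutual distance $\gtrsim h$. On it, $|a\wedge b|\gtrsim1$. Let $\cT$ be the set of tubes given by a maximal $\delta$-separated subset of $q^{-1}(\Lambda)$, and put
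\[
Y(T)=\{(b+za,z):z=j/k,\ 1\le j\le k\}.
\]
This is a $(\delta,s,O(1))$-set. For $z=j/k$ we have
\[
|b+za|^2=|a|^2j^2/k^2+2(a\cdot b)j/k+|b|^2\in h\Z.
\]
So at each of the $k$ heights, $\bigcup Y(T)$ lies on $O(1/h)$ spheres. Therefore
\[
\Big|\bigcup_{T\in\cT}Y(T)\Big|_\delta\lesssim kh^{-1}\delta^{1-d}\le\delta^{-s-d+\kappa}.
\]

\medskip
\noindent\textbf{Step 2. Reduction to three slices.}
Let $U$ have complexity at most $E$. We may assume that $U$ contains a tube and that $|U|\le1$. Let $\nu$ be the probability measure obtained by choosing a point of $\Lambda$ uniformly and then a uniformly distributed point of its orbit. The open balls $B(x_T,\delta/2)$ are disjoint, and each has $\nu$-measure comparable to $1/|\cT|$.

Choose $z_1,z_2,z_3\in[0,1]$ at mutual distance at least $\frac15$ with $|U_{z_i}|\le5|U|$. Put $S_i=\{y:B(y,\delta/4)\subset U_{z_i}\}$. If $T\subset U$, then $\pi_{z_i}(B(x_T,\delta/2))\subset S_i$. It is thus enough to prove
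\begin{equation}\label{eq:threeslices}
\nu\{x:\pi_{z_i}(x)\in S_i\text{ for }i=1,2,3\}\lesssim|U|^t\log^3(1/\delta).
\end{equation}

On the support of $\nu$ we have $|\pi_{z_i}(x)|^2\in[\frac12,3]$. For $\rho$ in this interval, let $f_i(\rho)=\sigma\{u:\sqrt\rho\,u\in S_i\}$. Then $\int f_i\lesssim|U|$. Also $f_i\lesssim|U|/\delta$, because the $\delta/4$-neighbourhood of $S_i$ lies in $U_{z_i}$. Split $[\frac12,3]$ into the set $\{f_i\le|U|\}$ and dyadic level sets of $f_i$, and apply (F6). This covers $[\frac12,3]$ by $O(\log(1/\delta))$ intervals $I$, each with a number $\ell\in[\delta,1]$ such that
\[
|I|\lesssim\ell,\qquad f_i\lesssim|U|/\ell\ \text{ on }I.
\]
Fix one such pair $(I_i,\ell_i)$ for each $i$, and relabel so that $\ell_1\le\ell_2\le\ell_3$. We show that the part of the event in \eqref{eq:threeslices} where $|\pi_{z_i}(x)|^2\in I_i$ for all $i$ has probability $\lesssim|U|^t$.

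\medskip
\noindent\textbf{Step 3. Radial and angular probabilities.}
The three numbers $|\pi_{z_i}(x)|^2$ are obtained from $q(x)$ by a Vandermonde matrix with bounded inverse. So $q(x)$ is confined to a parallelepiped with edges $O(\ell_1),O(\ell_2),O(\ell_3)$. The probability of this is at most a constant times the volume of the Minkowski sum of the parallelepiped and a box with sides $hk^2,hk,h$. That volume is at most a constant times the product of the three longest of these six edges. Since $\ell_i\ge\delta$, the probability is
\[
\lesssim\max\{\ell_1,hk^2\}\max\{\ell_2,hk\}\max\{\ell_3,h\}\le\ell_1^{1-\kappa-2s}\ell_2^{1-\kappa-s}\ell_3^{1-\kappa}.
\]

Given $q(x)$, the directions of $\pi_{z_2}(x)$ and $\pi_{z_3}(x)$ form a uniformly distributed pair at a fixed angle. This angle is bounded away from $0$ and $\pi$, since $|a\wedge b|\gtrsim1$. By (F5), the conditional probability that these two points lie in $S_2$ and $S_3$ is $\lesssim(|U|^2/(\ell_2\ell_3))^{1-1/d}$.

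Multiply the two bounds, and use $\ell_1\le\ell_2\le\ell_3$ and $3\kappa+3s=1+\frac1d$. The result is at most a constant times
\[
|U|^t\,\ell_1^{1-\kappa-2s}\ell_2^{1/d-\kappa-s}\ell_3^{1/d-\kappa}\le|U|^t\,\ell_2^{\kappa}\,\ell_3^{1/d-\kappa}\le|U|^t.
\]
Summing over the triples of intervals proves \eqref{eq:threeslices}.
\end{proof}

\end{document}
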